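\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}{\mathsf{T}}
\newcommand{\Hom}{\operatorname{Hom}}
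\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\RGamma}{\mathbf{R}\Gamma}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\lk}{\operatorname{lk}}

\title{Disconnected stability manifolds for abelian quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The space of Bridgeland stability conditions attached to a finite abelian subgroup of $\SL(2,\CC)$ is connected by a theorem of Ishii, Ueda and Uehara. We show that this fails in every dimension $n\geq 4$: if a finite abelian subgroup of $\SL(n,\CC)$ has no short invariant Laurent monomials other than the powers of $x_1\cdots x_n$, then its stability manifold has infinitely many connected components. The reason is that there is a spherical object which is not isomorphic to its complex conjugate. We deduce that in every dimension $n\geq 4$ there is a smooth projective toric variety whose stability manifold has infinitely many components, and whose full exceptional collections form infinitely many braid group orbits.
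\end{abstract}

\maketitle

\section{Introduction}
Let $G\subset \SL(n,\CC)$ be a finite subgroup, and let $\cD_G$ be the bounded derived category of $G$-equivariant coherent sheaves on $\CC^n$ with support at the origin. This is a Calabi--Yau category of dimension $n$, and its stability conditions in the sense of Bridgeland~\cite{Bridgeland07} form a complex manifold $\Stab(\cD_G)$. Those whose heart is the category of equivariant sheaves lie in a single connected component, denoted $\Stab^\dagger(\cD_G)$. For $n=2$, Bridgeland~\cite{Bridgeland09} described this component as a covering space of the complement of the root hyperplanes of the affine root system given by the McKay correspondence. When $G$ is also abelian, nothing else occurs. Ishii and Uehara~\cite{IU05} showed that every spherical object is obtained from a line bundle on an exceptional curve by shifts and twists along such line bundles, and Ishii, Ueda and Uehara~\cite{IUU10} proved that
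\[
\Stab(\cD_G)=\Stab^\dagger(\cD_G);
\]
the group of order two was treated by Okada~\cite{Okada06}.

The study of these manifolds beyond dimension two goes back to~\cite{Bridgeland06}, and the basic global problem is the following.

\begin{question}
\label{q:connected}
Let $G\subset \SL(n,\CC)$ be a finite abelian subgroup. Is $\Stab(\cD_G)$ connected?
\end{question}

Several related local Calabi--Yau categories are known to have connected stability manifolds, including the two-dimensional categories of Dynkin quivers \cite{BDL23} and the null categories of threefold flops \cite{HW22}. The distinguished component for the group of scalar matrices in $\SL(3,\CC)$ was described by Bayer and Macr\`{i}~\cite{BM11}, and Hara and Hirano~\cite{HH26} study stability conditions on more general noncommutative crepant resolutions in dimension three. In the other direction, Nordskova~\cite{Nordskova26} recently found the first smooth projective varieties with a disconnected stability manifold, namely the very general quintic threefold and a certain weak Fano threefold; see also Ouchi and Yoshida~\cite{OY26}. We know of no earlier example that comes from a quotient singularity.

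\medskip

We answer Question~\ref{q:connected} in the negative in all dimensions $n\geq 4$, and we show that the failure is typical. Choose coordinates $x_1,\dots,x_n$ in which $G$ is diagonal, and note that the monomial $x_1\cdots x_n$ is $G$-invariant. For $d\geq 1$, we say that $G$ is \emph{$d$-large} if every $G$-invariant Laurent monomial $x_1^{u_1}\cdots x_n^{u_n}$ with $|u_i|\leq d$ for all $i$ is a power of $x_1\cdots x_n$.

\begin{theorem}
\label{thm:mainintro}
For each $n\geq 4$ there is an integer $d$ such that, for every $d$-large finite abelian subgroup $G\subset \SL(n,\CC)$, the manifold $\Stab(\cD_G)$ has infinitely many connected components.
\end{theorem}

The hypothesis holds for the diagonal subgroup $(\ZZ/m)^{n-1}$ once $m>2d$. In this case $\CC^n/G$ has a projective crepant resolution, so Theorem~\ref{thm:mainintro} is also a statement about a smooth toric Calabi--Yau variety. The hypothesis holds equally for almost all isolated cyclic quotient singularities of large prime order (see Examples~\ref{exa:fermat} and \ref{exa:cyclic}).

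The components are told apart by complex conjugation. If we regard equivariant sheaves as modules graded by the character group of $G$, then $\cD_G$ is defined over $\RR$, so each object $E$ has a conjugate $\overline{E}$. We call an autoequivalence \emph{real} if it commutes with conjugation on isomorphism classes of objects. The real autoequivalences form a group. It contains the shifts, the tensor products with characters, the twists along the simple sheaves, and all composites of toric wall-crossing functors and tensor products with line bundles on crepant models of $\CC^n/G$.

\begin{theorem}
\label{thm:sphericalintro}
For $G$ as in Theorem~\ref{thm:mainintro}, there is a spherical object $S\in \cD_G$ satisfying
\begin{equation}
\label{eqn:separated}
\Hom^i(S,\overline{S})=0\quad\text{for all }i\leq 0.
\end{equation}
No nonzero power of the twist $\tw_S$ is real, and the components $\tw_S^k\big(\Stab^\dagger(\cD_G)\big)$ for $k\in \ZZ$ are pairwise distinct.
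\end{theorem}

Thus, although $\cD_G$ is given by purely combinatorial data, neither its spherical objects nor its autoequivalences are all defined over $\QQ$. In particular, the group generated by the familiar autoequivalences listed above has infinite index in the full autoequivalence group.

\medskip

The object $S$ also has consequences for projective varieties. Bondal and Polishchuk~\cite{BP93} conjectured that mutations and shifts act transitively on full exceptional collections. This was disproved by Chang, Haiden and Schroll~\cite{CHS23} for certain partially wrapped Fukaya categories, and by Nordskova~\cite{Nordskova26} for a weak Fano threefold. It turns out that toric varieties already provide counterexamples.

\begin{theorem}
\label{thm:toricintro}
For each $n\geq 4$ there is a smooth projective toric variety $Z$ of dimension $n$ such that $\Stab(D(Z))$ has infinitely many connected components, and such that the full exceptional collections in $D(Z)$ form infinitely many orbits under mutations and shifts.
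\end{theorem}

We make no claim to the idea of separating components by a symmetry that acts trivially on the Grothendieck group; it rests on \cite[Lemma~6.4]{Bridgeland07}, and the reader may compare \cite{Nordskova26,OY26}. The main work here is the construction of $S$. Our model is a rank one local system of order three on a three-dimensional rational homology ball. No such manifold embeds in $\RR^3$, because a compact polyhedron in $\RR^3$ has torsion-free homology. We therefore allow its $2$-handles to pass through each other and through the rest of the manifold, and we give them half-open boundary conditions so that the crossings contribute nothing to the Ext groups. This use of half-open intervals is in the spirit of the doubling construction of microlocal sheaf theory \cite{Guillermou23}, though our calculation is elementary. The result is an exceptional complex of constructible sheaves on $\RR^3$ that differs from its conjugate. We place it inside the junior simplex of a crepant resolution and convert it to a complex of coherent sheaves, using a variant of Yanagawa's dictionary between squarefree modules and constructible sheaves \cite{Yanagawa03}.

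The junior simplex has dimension $n-1$, which is why we assume $n\geq 4$. Our method says nothing about the case $n=3$, and there we leave Question~\ref{q:connected} open.

\smallskip

\noindent\textbf{Notation}
All varieties are complex, and $D(Y)$ is the bounded derived category of coherent sheaves on $Y$. We write $\Hom^i(E,F)=\Hom(E,F[i])$ and $\one=(1,\dots,1)\in \ZZ^n$. Stability conditions are locally finite; our statements and proofs are unchanged if one imposes the support property. For a locally closed subset $W$ of a topological space, $\CC_W$ is the extension by zero of the constant sheaf on $W$.

\section{Conjugation and spherical twists}
\label{sec:conjugation}
In this section we reduce the disconnectedness statements to the existence of one spherical object.

\subsection{Real stability conditions}
Let $G\subset \SL(n,\CC)$ be a finite diagonal subgroup with $n\geq 2$, and let $M_G\subseteq \ZZ^n$ be the lattice of exponents of the $G$-invariant Laurent monomials, so $\one\in M_G$. A $G$-equivariant coherent sheaf on $\CC^n$ is the same thing as a finitely generated $(\ZZ^n/M_G)$-graded module over $A:=\CC[x_1,\dots,x_n]$. The \emph{conjugate} $\overline{E}$ of a graded module $E$ has the same underlying graded abelian group and the same action of $x_1,\dots,x_n$, but scalars act through their complex conjugates. This defines a conjugate-linear exact involution of $\cD_G$. It preserves the degree of each element, so it fixes each simple sheaf $\cO_0\otimes\rho$ up to isomorphism. These sheaves give a basis of the Grothendieck group $K(\cD_G)$, on which conjugation therefore acts trivially.

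Similarly, a smooth projective toric variety $Z$ has a standard model over $\RR$, which gives a conjugate-linear exact involution $E\mapsto \overline{E}$ of $D(Z)$. This also acts trivially on the Grothendieck group, which is a lattice of finite rank generated by line bundles.

For the rest of this section, $\cD$ denotes either $\cD_G$ or $D(Z)$ with $\dim Z=n$. The conjugate $\overline{\sigma}$ of a stability condition $\sigma$ on $\cD$ has the same central charge as $\sigma$, and its semistable objects of a given phase are the conjugates of those of $\sigma$. We say that $\sigma$ is \emph{real} if $\overline{\sigma}=\sigma$. Equivalently, the heart of $\sigma$ is preserved by conjugation. Write $\phi^+_\sigma(E)$ and $\phi^-_\sigma(E)$ for the largest and smallest phases of the Harder--Narasimhan factors of a nonzero object $E$.

\begin{lemma}
\label{lem:openclosed}
The real stability conditions form a union of connected components of $\Stab(\cD)$.
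\end{lemma}

\begin{proof}
The distance between the slicings of $\sigma$ and $\tau$ is
\[
\delta(\sigma,\tau)=\sup_{E\neq 0}\max\big\{|\phi^+_\sigma(E)-\phi^+_\tau(E)|,\ |\phi^-_\sigma(E)-\phi^-_\tau(E)|\big\}\in[0,\infty].
\]
It satisfies the triangle inequality, it is invariant under conjugation, and $\{\tau \mid \delta(\sigma,\tau)<\frac12\}$ is a neighbourhood of $\sigma$. Suppose that $\delta(\sigma,\tau)<\frac12$ and that $\sigma$ is real. Then $\delta(\tau,\overline{\tau})<1$. Since $\tau$ and $\overline{\tau}$ have the same central charge, they are equal by \cite[Lemma~6.4]{Bridgeland07}. The roles of $\sigma$ and $\tau$ are symmetric, so the real locus and its complement are both open.
\end{proof}

\subsection{Twisting along a nonreal object}
An object $S\in \cD$ is \emph{spherical} if $\RHom(S,S)\cong \CC\oplus \CC[-n]$, and if in addition $S\otimes\omega_Z\cong S$ in the case $\cD=D(Z)$. Following Seidel and Thomas~\cite{ST01}, such an object defines an autoequivalence $\tw_S$ that fits into exact triangles
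\begin{equation}
\label{eqn:twist}
\RHom(S,E)\otimes S\longrightarrow E\longrightarrow \tw_S(E)
\end{equation}
and satisfies $\tw_S(S)\cong S[1-n]$. The object $\overline{S}$ is also spherical, and \eqref{eqn:twist} shows that the conjugate of $\tw_S(E)$ is isomorphic to $\tw_{\overline{S}}(\overline{E})$.

\begin{proposition}
\label{prop:criterion}
Let $\sigma$ be a real stability condition on $\cD$, and let $S\in\cD$ be a spherical object satisfying \eqref{eqn:separated}. Then $\tw_S^N(\sigma)$ is not real for $N\gg 0$.
\end{proposition}

\begin{proof}
Write $\tw=\tw_{\overline{S}}$. We claim first that $\Hom(S,\tw^N(S))\neq 0$ for all $N\geq 0$. For $j\geq 0$, we have
\[
\RHom\big(\overline{S},\tw^j(S)\big)\cong \RHom\big(\tw^{-j}(\overline{S}),S\big)\cong \RHom(\overline{S},S)[-j(n-1)],
\]
and this is concentrated in positive degrees by the conjugate of \eqref{eqn:separated}. The first term of the triangle
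\[
\RHom\big(\overline{S},\tw^j(S)\big)\otimes \overline{S}\longrightarrow \tw^j(S)\longrightarrow \tw^{j+1}(S)
\]
is therefore a direct sum of objects $\overline{S}[-i]$ with $i\geq 1$, and it receives no nonzero morphism from $S$ by \eqref{eqn:separated}. Hence $\Hom(S,\tw^j(S))\to \Hom(S,\tw^{j+1}(S))$ is injective, and the claim follows by induction.

The claim gives a nonzero morphism $\tw^{-N}(S)\to S$, so
\begin{equation}
\label{eqn:phasebound}
\phi^-_\sigma\big(\tw^{-N}(S)\big)\leq \phi^+_\sigma(S).
\end{equation}
Now suppose that $\tw_S^N(\sigma)$ is real. Its conjugate is $\tw^N(\sigma)$, so $\tw_S^N(\sigma)=\tw^N(\sigma)$. Computing the smallest phase of $S$ with respect to each side gives
\[
\phi^-_\sigma\big(\tw^{-N}(S)\big)=\phi^-_\sigma\big(\tw_S^{-N}(S)\big)=\phi^-_\sigma(S)+N(n-1).
\]
Together with \eqref{eqn:phasebound}, this bounds $N$.
\end{proof}

\begin{corollary}
\label{cor:components}
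In the situation of Proposition~\ref{prop:criterion}, the stability conditions $\tw_S^k(\sigma)$ for $k\in\ZZ$ lie in pairwise distinct connected components of $\Stab(\cD)$, and no nonzero power of $\tw_S$ is real.
\end{corollary}

\begin{proof}
If two of them lie in the same component, then $\tw_S^k$ preserves the component of $\sigma$ for some $k>0$, so $\tw_S^{jk}(\sigma)$ is real for all $j$ by Lemma~\ref{lem:openclosed}. The same conclusion holds if $\tw_S^k$ is real. In either case, we contradict Proposition~\ref{prop:criterion}.
\end{proof}

\section{An exceptional complex of constructible sheaves}
\label{sec:topology}
We now work in the bounded derived category of sheaves of complex vector spaces on $\RR^3$, for which our reference is \cite{KS90}. Conjugating the scalars again defines an involution $\cF\mapsto\overline{\cF}$. We call a complex \emph{cubical} if it has compact support and if, for some $e\geq 1$, its cohomology sheaves are constant of finite rank along each open cell of the cubical grid with vertex set $\frac1e\ZZ^3$. Our goal is the following.

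\begin{proposition}
\label{prop:exceptional}
There is a cubical complex $\cF$ on $\RR^3$ such that $\RHom(\cF,\cF)\cong \CC$, and such that $\Hom^i(\cF,\overline{\cF})=0$ for $i\notin\{1,2\}$.
\end{proposition}

\subsection{The exterior of a graph}
Write $(x,y,z)$ for the coordinates on $\RR^3$. Consider the comb-shaped disc
\[
C=\big([0,10]\times[1,2]\big)\cup\bigcup_{0\leq i\leq 2}\big([4i,4i+2]\times[-1,1]\big)\subset \RR^2,
\]
and form the two closed curves
\[
\big\{(s,t,0)\mid (s,t)\in\partial C\big\}\quad\text{and}\quad \big\{(s+1,0,t)\mid (s,t)\in\partial C\big\}.
\]
They are disjoint, because they meet the $x$-axis at even and odd integers respectively. The second curve meets the disc $C\times\{0\}$ at $x=1,5,9$, each time in the same direction, so the curves can be oriented to have linking number $3$. Attach the ray $\{(0,2,z)\mid z\geq 0\}$ to the first curve and the ray $\{(1,y,2)\mid y\leq 0\}$ to the second. This creates no further intersections. Let $\Gamma$ be the image of the resulting graph under the map $v\mapsto 10v+(\frac12,\frac12,\frac12)$, and let
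\[
k_1\subset \{z=\tfrac12\}\quad\text{and}\quad k_2\subset\{y=\tfrac12\}
\]
be the images of the two closed curves.

The unit lattice cubes that meet $\Gamma$ form a regular neighbourhood of $\Gamma$. Define $H$ to be the union of the closed unit lattice cubes in $[-200,200]^3$ that do not meet $\Gamma$. This is a compact three-manifold with boundary. The cubes that meet $k_1$ form the product of an annulus in the $(x,y)$-plane with the interval $0\leq z\leq 1$. Let $B_1$ be the closed disc in the $(x,y)$-plane enclosed by the outer boundary of this annulus, and define a disc $B_2$ in the $(x,z)$-plane from $k_2$ in the same way. Both discs are unions of unit lattice squares. Set
\[
w_1=\big\{(x,y,\tfrac23)\mid (x,y)\in\partial B_1\big\}\quad\text{and}\quad w_2=\big\{(x,\tfrac23,z)\mid (x,z)\in \partial B_2\big\}.
\]
Each ray leaves its curve $k_j$ in the direction normal to the plane of that curve, so $w_1$ and $w_2$ are disjoint circles in the boundary $\partial H$.

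\begin{lemma}
\label{lem:H}
The manifold $H$ is connected, we have $H^2(H,\CC)=0$, and the restriction map
\[
H^1(H,\CC)\longrightarrow H^1(w_1,\CC)\oplus H^1(w_2,\CC)
\]
is an isomorphism. Moreover, there is a rank one local system $\cL$ on $H$ that is trivial on $w_1$ and on $w_2$, and that is not isomorphic to $\overline{\cL}$.
\end{lemma}

\begin{proof}
The complement of $H$ in $S^3=\RR^3\cup\{\infty\}$ deformation retracts onto the connected graph $\Gamma\cup\{\infty\}$, whose first homology has basis $k_1,k_2$. By Alexander duality, $H$ is connected, $H_2(H,\ZZ)=0$, and the linking numbers with $k_1$ and $k_2$ define an isomorphism $H_1(H,\ZZ)\cong\ZZ^2$. The curves $w_j$ and $k_j$ lie in distinct parallel planes, so $\lk(w_j,k_j)=0$. They are also isotopic in the complement of the other curve $k_{3-j}$. For suitable orientations we therefore have $[w_1]=(0,3)$ and $[w_2]=(3,0)$, which proves the statement about restriction. Finally, take $\cL$ to have monodromy $\exp(2\pi i\lk(\gamma,k_1)/3)$ along each loop $\gamma$.
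\end{proof}

From now on we regard $\cL$ as a sheaf on $\RR^3$ by extending by zero.

\subsection{Half-open handles}
Write $B_j^\circ$ for the interior of $B_j$. For $j=1,2$, define the sheaves $\cP_j=\CC_{P_j}$ and $\cR_j=\CC_{w_j}$, where
\[
P_1=\big\{(x,y)\in B_1^\circ,\ \tfrac13\leq z<\tfrac23\big\}\quad\text{and}\quad P_2=\big\{(x,z)\in B_2^\circ,\ \tfrac13\leq y<\tfrac23\big\}.
\]
The sets $P_1$ and $P_2$ cut through $H$ and through each other, but the next result shows that this does no harm.

\begin{lemma}
\label{lem:transparent}
Let $j\in\{1,2\}$, and let $\cG$ be one of the sheaves $\cL$, $\overline{\cL}$, $\cP_{3-j}$ or $\cR_{3-j}$. Then
\[
\RHom(\cP_j,\cG)=0=\RHom(\cG,\cP_j).
\]
\end{lemma}

\begin{proof}
We treat $j=1$; for $j=2$, exchange the roles of $y$ and $z$. The closure of $P_1$ is a compact subset of the open slab $U=\{0<z<1\}$, so both complexes may be computed on $U$. Let $\pi\colon U\to\RR^2$ be the projection. Since $H$ is a union of unit lattice cubes and $B_2$ is a union of unit lattice squares, we have $\cG|_U\cong\pi^{-1}\cG_0\cong \pi^!\cG_0[-1]$ for a sheaf $\cG_0$ on $\RR^2$. A half-open interval has no compactly supported cohomology, so $\mathbf{R}\pi_*\cP_1=\mathbf{R}\pi_!\cP_1=0$. Both statements now follow by adjunction.
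\end{proof}

\begin{lemma}
\label{lem:rim}
For $j\in\{1,2\}$, the following hold:
\begin{enumerate}
\item[(i)] $\RHom(\cP_j,\cP_j)\cong\CC$ and $\RHom(\cP_j,\cR_j)=0$;
\item[(ii)] there is a morphism $\alpha_j\colon \cR_j\to\cP_j[2]$ such that composition with $\alpha_j$ is an isomorphism $\RHom(\cR_j,\cR_j)\to\RHom(\cR_j,\cP_j[2])$; and
\item[(iii)] $\RHom(\cR_j,\cL)=0=\RHom(\cR_j,\overline{\cL})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extension by zero from a locally closed subset is fully faithful, and $P_j$ is contractible, so $\RHom(\cP_j,\cP_j)\cong \CC$. Let $\iota\colon w_j\to\RR^3$ be the inclusion. As $w_j$ is disjoint from $P_j$, we have $\iota^{-1}\cP_j=0$, and this completes the proof of (i).

For any complex $\cG$ we have $\RHom(\cR_j,\cG)\cong \RGamma(w_j,\iota^!\cG)$. Recall that for a locally closed convex cone $W\subseteq\RR^2$, the costalk of $\CC_W$ at the origin is $\RGamma_c(W,\CC)$. There is a neighbourhood $w_j\times \RR^2$ of $w_j$ in which $P_j$ is the product of $w_j$ with an open quadrant. Hence $\iota^!\cP_j$ is the constant sheaf placed in degree two, and any trivialisation of it defines a morphism $\alpha_j$ as in (ii). Finally, near each point of $w_j$ the manifold $H$ is the product of an arc of $w_j$ with a closed half-plane. The latter has no compactly supported cohomology, so $\iota^!\cL=0=\iota^!\overline{\cL}$, which gives (iii).
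\end{proof}

The complex that plays the role of a $2$-handle attached along $w_j$ is the object $\cQ_j$ defined by the exact triangle
\begin{equation}
\label{eqn:Q}
\cP_j[1]\longrightarrow\cQ_j\longrightarrow\cR_j\stackrel{\alpha_j}{\longrightarrow}\cP_j[2].
\end{equation}
The space $\Hom(\cR_j,\cP_j[2])$ is one-dimensional, so $\overline{\cQ_j}\cong\cQ_j$. Put $\cQ=\cQ_1\oplus\cQ_2$.

\begin{lemma}
\label{lem:Q}
We have $\RHom(\cQ,\cQ)\cong\CC^2$, spanned by the identity morphisms of $\cQ_1$ and $\cQ_2$. Moreover, $\RHom(\cQ,\cL)=0=\RHom(\cQ,\overline{\cL})$, and the morphism $\cQ_j\to \cR_j$ induces an isomorphism
\[
\RHom(\cL,\cQ_j)\cong\RGamma(w_j,\cL^\vee).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:rim}(ii) gives $\RHom(\cR_j,\cQ_j)=0$. Using \eqref{eqn:Q} and Lemma~\ref{lem:rim}(i), we obtain
\[
\RHom(\cQ_j,\cQ_j)\cong\RHom(\cP_j[1],\cQ_j)\cong\RHom(\cP_j[1],\cP_j[1])\cong\CC.
\]
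The sheaves $\cR_1$ and $\cR_2$ have disjoint supports, so Lemma~\ref{lem:transparent} shows that there are no nonzero morphisms of any degree between $\cQ_1$ and $\cQ_2$. The remaining statements follow from \eqref{eqn:Q}, Lemma~\ref{lem:transparent} and Lemma~\ref{lem:rim}(iii), because $\RHom(\cL,\cR_j)\cong \RGamma(w_j,\cL^\vee)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exceptional}]
Since $\cL$ is trivial on $w_j$, the space $\Hom(\cL,\cQ_j)$ is one-dimensional by Lemma~\ref{lem:Q}. Choose generators $f_1,f_2$, and define a cubical complex $\cF$ by the exact triangle
\begin{equation}
\label{eqn:F}
\cF\longrightarrow\cL\xrightarrow{(f_1,f_2)}\cQ.
\end{equation}
Composition with $(f_1,f_2)$ maps $\RHom(\cQ,\cQ)\cong \CC^2$ isomorphically onto the degree zero part of $\RHom(\cL,\cQ)$, so
\[
\RHom(\cF,\cQ)\cong\bigoplus_{j=1,2}H^1(w_j,\cL^\vee)[-1].
\]
Let $\cF'\to\cL'\to\cQ$ denote either the triangle \eqref{eqn:F} or its conjugate. As $\RHom(\cQ,\cL')=0$, we have $\RHom(\cF,\cL')\cong\RHom(\cL,\cL')\cong \RGamma(H,\cL^\vee\otimes\cL')$. Applying $\RHom(\cF,-)$ therefore gives an exact triangle
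\begin{equation}
\label{eqn:FF}
\RHom(\cF,\cF')\longrightarrow\RGamma(H,\cL^\vee\otimes\cL')\longrightarrow\bigoplus_{j=1,2}H^1(w_j,\cL^\vee)[-1].
\end{equation}

Suppose that $\cF'=\cF$. In degree one, the second map in \eqref{eqn:FF} is restriction to $w_1$ and $w_2$ followed by multiplication by the nowhere vanishing sections $f_1$ and $f_2$. Lemma~\ref{lem:H} shows that this is an isomorphism, and that the only other cohomology of $H$ is $H^0(H,\CC)=\CC$. Hence $\RHom(\cF,\cF)\cong\CC$.

Suppose instead that $\cF'=\overline{\cF}$. The local system $\cL^\vee\otimes\overline{\cL}$ is nontrivial, so it has no nonzero sections. It has no cohomology in degree greater than two, because $H$ is a connected three-manifold with nonempty boundary. Triangle \eqref{eqn:FF} now shows that $\Hom^i(\cF,\overline{\cF})=0$ for $i\notin\{1,2\}$.
\end{proof}

\begin{remark}
Attaching two discs to $H$ along $w_1$ and $w_2$ gives a rationally acyclic space with first homology $(\ZZ/3)^2$, and $\cL$ extends over it. Triangle \eqref{eqn:FF} has the same form as the triangle that computes the cohomology of this space with coefficients in $\cL^\vee\otimes \cL'$.
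\end{remark}

\section{Sheaves on the junior simplex}
\label{sec:toric}
Next we turn the complex $\cF$ into a complex of multigraded modules. Fix $n\geq 4$, and rescale $\RR^3$ so that $\cF$ is cubical with respect to the grid $\ZZ^3$.

\subsection{A toric crepant resolution}
For $\ell\geq 1$, let $G_\ell\cong(\ZZ/\ell)^{n-1}$ be the group of diagonal matrices in $\SL(n,\CC)$ whose order divides $\ell$. The lattice points in the junior simplex of $\CC^n/G_\ell$ are the vectors $\frac1\ell(a_1,\dots,a_n)$ with $a_i\in\ZZ_{\geq 0}$ and $\sum_i a_i=\ell$. The coordinates $t_i=a_1+\dots+a_i$ identify this simplex with
\[
\Delta=\{0\leq t_1\leq\dots\leq t_{n-1}\leq \ell\}\subset\RR^{n-1},
\]
and they identify its affine lattice with $\ZZ^{n-1}$. The hyperplanes $t_i=k$ and $t_i-t_j=k$ for $k\in \ZZ$ cut $\Delta$ into unimodular simplices, and the resulting triangulation $\Sigma$ is regular because it is induced by a hyperplane arrangement (compare \cite[Chapter~III]{KKMS73}). It therefore defines a projective toric crepant resolution
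\[
Y_\ell\longrightarrow \CC^n/G_\ell.
\]

Every face of a unit lattice cube that lies in $\Delta$ is a union of simplices of $\Sigma$. For $\ell$ sufficiently large, we may therefore identify a lattice box in $\RR^3$ that contains the support of $\cF$ with a subcomplex $K$ of $\Sigma$ lying in the interior of $\Delta$. We fix such an $\ell$, and we write $Y=Y_\ell$ and $T=(\CC^*)^n/G_\ell$.

Let $D_i\subset Y$ be the toric divisor of a vertex $i$ of $\Sigma$. For a nonempty simplex $\sigma$ of $K$, the subvariety $V_\sigma=\bigcap_{i\in\sigma}D_i$ is proper and lies over the origin. The function $x_1\cdots x_n$ on $Y$ has divisor $\partial Y:=\sum_i D_i$. For $c\in\ZZ$ and for any representation $W$ of $T$, we write $W_c$ for the subspace of $W$ that has the same weight as $(x_1\cdots x_n)^c$.

\begin{lemma}
\label{lem:strata}
Let $\sigma,\tau$ be nonempty simplices of $K$, and let $c\geq 0$. Then $\RHom_Y(\cO_{V_\sigma},\cO_{V_\tau})_c$ vanishes unless $c=0$ and $\sigma\subseteq\tau$, in which case it is one-dimensional and spanned by the restriction map.
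\end{lemma}

\begin{proof}
Let $D$ be an effective $T$-invariant divisor. The sheaf $\cO_{V_\tau}(D)$ is the quotient of $\cO_Y(D)$ by the sum of the subsheaves $\cO_Y(D-D_i)$ for $i\in\tau$. On the affine chart of any simplex containing $\tau$, the $T$-invariant sections of $\cO_Y(D)$ are the constant functions, and these survive in the quotient if and only if no $D_i$ with $i\in\tau$ is a component of $D$. Such charts cover $V_\tau$ and are closed under intersection. The \v{C}ech complex then shows that $\RGamma(\cO_{V_\tau}(D))_0$ is $\CC$ in degree zero if no $D_i$ with $i\in \tau$ is a component of $D$, and is zero otherwise.

The Koszul complex resolves $\cO_{V_\sigma}$ by the line bundles $\cO_Y(-D_I)$, where $D_I=\sum_{i\in I}D_i$ and $I$ runs over the sets of vertices of $\sigma$. Division by $(x_1\cdots x_n)^c$ gives
\[
\RHom_Y\big(\cO_Y(-D_I),\cO_{V_\tau}\big)_c\cong\RGamma\big(\cO_{V_\tau}(D_I+c\,\partial Y)\big)_0.
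\]
For $c\geq 1$ this vanishes, as $\tau$ is nonempty. For $c=0$ it is $\CC$ when $I$ contains no vertex of $\tau$, and it is zero otherwise. Thus $\RHom_Y(\cO_{V_\sigma},\cO_{V_\tau})_0$ is the tensor product, over the vertices of $\sigma$ that are not in $\tau$, of the acyclic complexes $\CC\xrightarrow{1}\CC$. The result follows.
\end{proof}

Let $D_\Sigma(K)$ be the category of bounded complexes of sheaves on $K$ whose cohomology sheaves are constant of finite rank along each open simplex. Write $D^T(Y)$ for the bounded derived category of $T$-equivariant coherent sheaves on $Y$.

\begin{proposition}
\label{prop:dictionary}
There is an exact contravariant functor $\Xi\colon D_\Sigma(K)\to D^T(Y)$ that commutes with conjugation, takes values in complexes supported over the origin, and satisfies
\[
\Hom^i_Y\big(\Xi(\cG),\Xi(\cG')\big)_c\cong
\begin{cases}
\Hom^i(\cG',\cG) & \text{if }c=0,\\
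\Hom^{n-i}(\cG,\cG')^* & \text{if }c=-1,\\
0 & \text{otherwise.}
\end{cases}
\]
\end{proposition}

\begin{proof}
Regard the simplices as closed subsets of $K$. The complex $\RHom(\CC_\tau,\CC_\sigma)$ computes the relative cohomology of the pair $(\sigma,\sigma\setminus\tau)$. It is spanned by the restriction map if $\sigma\subseteq\tau$, and it vanishes otherwise because $\sigma\setminus\tau$ is then convex and nonempty. The sheaves $\CC_\sigma$ generate $D_\Sigma(K)$ as a triangulated category, so $D_\Sigma(K)$ is equivalent to the bounded homotopy category of finite direct sums of these sheaves.

Define $\Xi$ on this homotopy category by sending $\CC_\sigma$ to $\cO_{V_\sigma}$, and by sending the restriction map $\CC_\tau\to\CC_\sigma$ to the restriction map $\cO_{V_\sigma}\to\cO_{V_\tau}$. On both sides, conjugation amounts to conjugating the matrices of the differentials, so $\Xi$ commutes with conjugation. The formula for $c\geq 0$ holds for the generators by Lemma~\ref{lem:strata}, where for $c=0$ the isomorphism is induced by $\Xi$. It therefore holds for all objects.

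The form $dx_1\wedge\dots\wedge dx_n$ trivialises $\omega_Y$, and it has the weight of $x_1\cdots x_n$. Hence, for $E,E'\in D^T(Y)$ with proper support, Serre duality identifies $\Hom^i_Y(E,E')_c$ with the dual of $\Hom_Y^{n-i}(E',E)_{-1-c}$. This gives the formula for $c\leq -1$.
\end{proof}

\subsection{Multigraded modules}
We use the derived McKay correspondence for abelian groups in the following form; see \cite[Theorem~4.2]{Kawamata05} and \cite{CIJS15}.

\begin{theorem}[Kawamata, Coates--Iritani--Jiang--Segal]
\label{thm:McKay}
Let $G\subset\SL(n,\CC)$ be a finite diagonal subgroup, and let $Y'\to\CC^n/G$ be a projective toric crepant resolution. Then $Y'$ is joined to $[\CC^n/G]$ by a sequence of crepant wall-crossings of smooth toric Deligne--Mumford stacks over $\CC^n/G$. For each of these, pulling back to the common toric blow-up and pushing forward is an equivalence of bounded derived categories, both with and without equivariance for the torus $(\CC^*)^n/G$.
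\end{theorem}

These functors are defined over $\QQ$, so the composite equivalence commutes with conjugation. It also commutes with twisting by characters of the torus, and it identifies the objects supported over the origin on the two sides.

For a complex $S$ of $\ZZ^n$-graded $A$-modules and $u\in\ZZ^n$, write $S(u)$ for the shift of the grading by $u$. We write $\Hom_{\mathrm{gr}}$ for morphisms in the derived category of $\ZZ^n$-graded modules.

\begin{corollary}
\label{cor:graded}
There is a bounded complex $S$ of finitely generated $\ZZ^n$-graded $A$-modules, with cohomology of finite length, such that
\[
\bigoplus_{c\in\ZZ}\RHom_{\mathrm{gr}}\big(S,S(c\one)\big)\cong\CC\oplus\CC[-n]
\quad\text{and}\quad
\bigoplus_{c\in\ZZ}\Hom^i_{\mathrm{gr}}\big(S,\overline{S}(c\one)\big)=0\text{ for }i\leq 0.
\]
\end{corollary}

\begin{proof}
Regard $\cF$ as an object of $D_\Sigma(K)$, which does not change its Ext groups, and set $E=\Xi(\cF)$. By Propositions~\ref{prop:exceptional} and \ref{prop:dictionary}, we have $\bigoplus_c\RHom_Y(E,E)_c\cong\CC\oplus\CC[-n]$, while $\bigoplus_c\Hom^i_Y(E,\overline{E})_c$ vanishes unless $i\in\{1,2,n-2,n-1\}$. The $T$-equivariant coherent sheaves on $[\CC^n/G_\ell]$ are the finitely generated $\ZZ^n$-graded $A$-modules, so we may take $S$ to be the image of $E$ under the equivariant equivalence of Theorem~\ref{thm:McKay}.
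\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:mainintro} and \ref{thm:sphericalintro}]
Let $S$ be as in Corollary~\ref{cor:graded}, and let $S'$ denote either $S$ or $\overline{S}$. Since these complexes have cohomology of finite length, $\RHom_{\mathrm{gr}}(S,S'(u))$ is nonzero for only finitely many $u\in\ZZ^n$. Choose $d$ so that all such $u$ lie in $[-d,d]^n$.

Now let $G$ be $d$-large. Coarsening the grading makes $S$ and $\overline{S}$ into conjugate objects of $\cD_G$, and we have
\[
\RHom_{\cD_G}(S,S')\cong\bigoplus_{u\in M_G}\RHom_{\mathrm{gr}}\big(S,S'(u)\big)=\bigoplus_{c\in\ZZ}\RHom_{\mathrm{gr}}\big(S,S'(c\one)\big),
\]
because $M_G$ contains $\ZZ\one$ and $M_G\cap[-d,d]^n\subseteq \ZZ\one$. Corollary~\ref{cor:graded} shows that $S$ is spherical in $\cD_G$ and satisfies \eqref{eqn:separated}. The equivariant sheaves supported at the origin form a heart of finite length that is preserved by conjugation. Any stability condition $\sigma\in\Stab^\dagger(\cD_G)$ with this heart is therefore real, and both theorems follow from Corollary~\ref{cor:components}.
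\end{proof}

\section{Toric varieties and examples}
It remains to pass from the local Calabi--Yau category to a projective variety, and to exhibit some groups to which our results apply.

\begin{proof}[Proof of Theorem~\ref{thm:toricintro}]
Let $d$ be as in Theorem~\ref{thm:mainintro}, and choose $m>2d$. The lattice $M_{G_m}$ consists of the vectors whose entries are all congruent modulo $m$, so $G_m$ is $d$-large. Theorems~\ref{thm:sphericalintro} and \ref{thm:McKay} give an object $S\in D(Y_m)$ with proper support that satisfies $\RHom(S,S)\cong\CC\oplus\CC[-n]$ and \eqref{eqn:separated}. Since $Y_m$ is a smooth quasi-projective toric variety, it is a torus-invariant open subset of a smooth projective toric variety $Z$. Extend $S$ by zero to $Z$. This does not change the Ext groups, and $S\otimes\omega_Z\cong S$ because $\omega_{Y_m}$ is trivial. Thus $S$ is a spherical object of $D(Z)$ satisfying \eqref{eqn:separated}.

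Kawamata~\cite{Kawamata06,Kawamata13} constructs a full exceptional collection $\mathbf{E}=(E_1,\dots,E_r)$ in $D(Z)$. Its members are obtained from line bundles by pulling back and pushing forward along toric morphisms, so each is isomorphic to its conjugate. After shifting them, we may assume that $\Hom^k(E_i,E_j)=0$ for $i\neq j$ and $k\leq 0$. The extension closure of $E_1,\dots,E_r$ is then the heart of a bounded $t$-structure \cite[Lemma~3.14]{Macri07}, and it has finite length with simple objects $E_1,\dots,E_r$. Any stability condition $\sigma$ with this heart is real, so Corollary~\ref{cor:components} proves the first statement.

For the second statement, we claim that the collections $\tw_S^k(\mathbf{E})$ for $k\in\ZZ$ lie in distinct orbits. Autoequivalences commute with mutations and shifts, so otherwise there is some $k>0$ such that $\tw_S^{jk}(\mathbf{E})$ lies in the orbit of $\mathbf{E}$ for all $j$. Conjugation also commutes with mutations and shifts, so every member of a collection in this orbit is isomorphic to its conjugate. The heart of $\tw_S^{jk}(\sigma)$ is then preserved by conjugation for all $j$, which contradicts Proposition~\ref{prop:criterion}.
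\end{proof}

\begin{example}[\textbf{Hypersurface case}]
\label{exa:fermat}
The quotient $\CC^n/G_m$ is the hypersurface
\[
(v^m=y_1\cdots y_n)\subset\CC^{n+1}.
\]
We have just seen that $G_m$ is $d$-large for $m>2d$. For $n\geq 4$ and all sufficiently large $m$, it follows from Theorem~\ref{thm:McKay} that on every projective toric crepant resolution of this hypersurface, the category of complexes supported over the origin has a stability manifold with infinitely many components. For $n=2$, the same equation defines the singularity of type $A_{m-1}$, where the stability manifold is connected for all $m$ by \cite{IUU10}.
\end{example}

\begin{example}[\textbf{Isolated case}]
\label{exa:cyclic}
Let $p>2d$ be prime, and consider the cyclic groups of type $\frac1p(a_1,\dots,a_n)$, where the weight vector $a$ runs over the hyperplane $\sum_i a_i=0$ in $\mathbb{F}_p^n$. For each $u\in[-d,d]^n\cap\ZZ^n$ that is not a multiple of $\one$, the condition $\sum_i u_ia_i=0$ cuts out a proper linear subspace of this hyperplane, as does each of the conditions $a_i=0$. The weight vectors that avoid all of these subspaces define $d$-large groups acting freely away from the origin, and they form a proportion of at least
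\[
1-\frac{(2d+1)^n+n}{p}
\]
of all weight vectors. Hence, for fixed $n\geq 4$, the proportion of weight vectors that give an isolated singularity with a disconnected stability manifold tends to one as $p\to\infty$.
\end{example}

\end{document}
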